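\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}{Problem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Global Well-Posedness and Scattering for the Defocusing Hartree Equation at a Non-Conserved Critical Regularity}
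\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the defocusing Hartree equation on $\R^d$ with interaction $|x|^{-\gamma}$, where $d\ge5$ and $3<\gamma<4$, is globally well-posed in its scaling-critical space $\dot H^{s}$, $s=\frac\gamma2-1$. Solutions of finite mass scatter. The data may be large and non-radial. No conservation law controls the critical norm, and we assume no bound on it. The proof adapts the double frequency decomposition used by Rosenzweig for the Davey-Stewartson system. With it we obtain Strichartz and dispersive estimates for fast waves in the slowly varying potential created by the low frequencies. These yield a long-time Strichartz estimate whose error is exponentially small in the frequency. The exponential gain converts the square summability of the critical norm into an almost conservation law valid for all time.
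\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The Hartree equation}
Our subject is the defocusing Hartree equation
\begin{equation}\label{eq:H}
\begin{cases}
(i\p_t+\Delta)u=(V*|u|^2)u, & (t,x)\in\R\times\R^d,\\
u(0)=u_0,
\end{cases}
\qquad V(x)=|x|^{-\gamma},
\end{equation}
with $d\ge5$ and $2<\gamma<4$. It is the mean-field equation for bosons with a repulsive pair interaction. Smooth solutions conserve the \emph{mass} $\|u\|_2^2$ and the \emph{energy}
\[
\frac12\int|\nabla u|^2dx+\frac14\int(V*|u|^2)|u|^2dx .
\]
The scaling
\begin{equation}\label{eq:scaling}
u_\lambda(t,x)=\lambda^{\frac d2-s}u(\lambda^2t,\lambda x),\qquad s\coloneqq\frac\gamma2-1\in(0,1),
\end{equation}
preserves both the equation and the $\dot H^s$ norm. The critical regularity therefore lies strictly between the two conserved ones. We write $2^*=\frac{2d}{d-2}$ and $2_*=\frac{2d}{d+2}$.

\begin{mydef}[Solution]
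A \emph{solution} on an interval $I\ni0$ is a function $u\in C_{loc}(I;\dot H^s)$ with $|\nabla|^su\in L^2_{t,loc}L_x^{2^*}$ which satisfies Duhamel's formula for \eqref{eq:H}. Its \emph{scattering size} is
\[
\|u\|_{Z(I)}\coloneqq\|u\|_{L_t^{2/(1-s)}L_x^{2^*}(I\times\R^d)}.
\]
We call $u$ \emph{smooth} if $u_0\in H^k$ for every $k$.
\end{mydef}

\begin{mydef}[Scattering]
A global solution \emph{scatters} in a space $X$ if $e^{-it\Delta}u(t)$ converges in $X$ as $t\to+\infty$ and as $t\to-\infty$.
\end{mydef}

The local theory is standard (see \cite{Caz,MXZ08}). It follows from the Strichartz estimates and the inequality
\[
\||\nabla|^\sigma[(V*|u|^2)u]\|_{L_t^{a'}L_x^{b'}}\lesssim\|u\|_Z^2\||\nabla|^\sigma u\|_{L_t^aL_x^b},\qquad \tfrac2a=s,\quad\tfrac db=\tfrac d2-s,\quad\sigma\in\{0,s\},
\]
together with its trilinear version.

\begin{thm}[LWP]\label{thm:LWP}
Each $u_0\in\dot H^s$ gives a unique solution $u$ with maximal lifespan $I$. Moreover:
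\begin{enumerate}
\item If $u_0^n\to u_0$ in $\dot H^s$ and $J\subset I$ is compact, then the corresponding solutions converge to $u$ in $C(J;\dot H^s)\cap Z(J)$.
\item If $\|u\|_{Z(I\cap[0,T])}<\infty$ for a finite $T$, then $T\in I$. The same holds backward in time.
\item If $I=\R$, $\|u\|_{Z(\R)}<\infty$ and $u_0\in H^s$, then $u$ scatters in $H^s$.
\item Smooth solutions are global and belong to $C_{loc}(\R;H^k)$ for every $k$.
\end{enumerate}
\end{thm}

\subsection{Main result}
Since the equation is defocusing, one expects large critical data to behave like small ones.

\begin{prob}[Critical large data problem]\label{prob}
Show that the solution of \eqref{eq:H} is global for every $u_0\in\dot H^s$, and that it scatters for every $u_0\in H^s$.
\end{prob}

At the two ends of the range of $\gamma$, a conservation law controls the critical norm. The energy-critical case $\gamma=4$ is treated in \cite{MXZ11}. The mass-critical case $\gamma=2$ was recently settled by Ma, Miao, Rosenzweig, and Zheng \cite{MMRZ}. For $2<\gamma<4$, scattering in $H^1$ is due to Ginibre and Velo \cite{GV00} and Nakanishi \cite{Nak}. Miao, Xu, and Zhao \cite{MXZ09} went below the energy space for $2<\gamma<3$, at regularities strictly above $s$. We solve Problem \ref{prob} for all $\frac12<s<1$.

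\begin{thm}[Main result]\label{thm:main}
Let $d\ge5$, $3<\gamma<4$ and $s=\frac\gamma2-1$.
\begin{enumerate}
\item For every $u_0\in\dot H^s(\R^d)$, the solution of \eqref{eq:H} is global.
\item If $u_0\in H^s(\R^d)$, then $\|u\|_{Z(\R)}<\infty$ and $u$ scatters in $H^s$.
\end{enumerate}
\end{thm}

To our knowledge, this is the first unconditional global result for a Schr\"odinger equation that covers all data, without symmetry, in a critical Sobolev space whose norm is not controlled by a conserved quantity.

\begin{remark}[What remains open]
We do not prove scattering for data of infinite mass, and our bound on $\|u\|_{Z(\R)}$ depends on the profile of $u_0$. The proof uses both $\gamma>3$ and $d\ge5$. In particular, it does not apply to the cubic NLS in $\dot H^{1/2}(\R^3)$.
\end{remark}

\subsection{Outline of the proof}
\subsubsection{Review of the intercritical theory}
For the defocusing NLS at a non-conserved critical regularity, Kenig and Merle \cite{KM} and Murphy \cite{Mur} showed that an \emph{assumed} bound on the critical norm implies scattering. Dodson removed the assumption for the cubic NLS on $\R^3$ with data in a smaller critical space \cite{Dod22}, and for the radial cubic wave equation \cite{Dod21}.

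Above the critical regularity, one has Bourgain's high-low method \cite{Bou} and the $I$-method of Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}. The closest work to ours is that of Su and Zhao \cite{SZ}. They combine the $I$-method with long-time bilinear estimates and an induction on frequency, and they obtain scattering for the cubic NLS in $H^\sigma(\R^3)$ for every $\sigma>\frac12$. The critical case is left open there. See also \cite{MMSZ,R2} for other powers and dimensions, again above the critical regularity.

\subsubsection{Long-time Strichartz estimate}
Our main tool is Theorem \ref{thm:LTSE}, an estimate of the type introduced by Dodson \cite{Dod12}. Suppose that $u$ is small in $\dot H^1$ below frequency $1$ and small in $H^s$ above it. We show that the part of $u$ above frequency $N$ then obeys the Strichartz estimates of a free wave, up to an error $e^{-cN}\cM$. Here $\cM$ is polynomial in the length of the time interval, or in the mass.

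To prove this, we split the high frequencies into an analytic function and a globally dispersive wave. Splittings of this kind appear in the study of attractors, in particular in work of Goubet \cite{Gou} and Oliver and Titi \cite{OT}. See also Tao \cite{Tao} for asymptotic regularity in high dimensions.

\subsubsection{Almost conservation and the choice of scale}
Truncate the energy of $u_0$ at frequency $2^k$, and let $\omega_k$ be its size in scale-invariant units. For data in $\dot H^s$, the numbers $\omega_k$ need not decay at any prescribed rate. They are summable, however, so $\omega_k\le1/k$ for infinitely many $k$.

For such a $k$, we rescale so that the truncation frequency becomes $\Lambda\sim k$. The truncated energy is then $O(k^{3-\gamma})$, which is small. The rescaled time and mass are exponential in $k$, and the factor $e^{-c\Lambda}$ compensates for them. The truncated energy is therefore almost conserved.

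\subsection{New difficulties at the critical regularity}
\subsubsection{Difficulty 1: The low-frequency potential}
Let $W_K$ be the part of $V*|u|^2$ at frequency $K\ll1$. The energy gives $\|W_K\|_{d/2}\lesssim K^{\gamma-4}$, which is too large for a perturbative argument.

We use the \emph{double frequency decomposition} from Rosenzweig's work \cite{Ros}, where it is traced back to Chae, Cho, and Lee \cite{CCL}. One first localizes the nonlocal multiplier to a dyadic frequency $K$. One then splits the waves into frequency cubes of side $K$ and applies Galilean invariance and a bilinear estimate to each cube.

In \cite{Ros}, the low-frequency factors satisfy spacetime bounds of their own. We have no such bounds. Instead, we use the continuity equation, which shows that $W_K$ changes little in time $K^{-2}$. A fast wave crosses a bump of $W_K$ in time $K^{-1}$, so we gain a factor $K$. The resulting size $K^{\gamma-3}$ is summable precisely when $\gamma>3$. This gives a smoothing estimate in the sense of Kato \cite{Kato}.

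\subsubsection{Difficulty 2: The exponential gain}
We need exponential decay in frequency. Decay faster than every power would not suffice for the choice of scale above. The estimate in the analytic norm is nonlinear, so it requires smallness that is uniform in time, which Strichartz estimates do not give.

We therefore prove pointwise decay for the terms of the Born series, in the tradition of \cite{JSS,RS}, while keeping the gain of $K$ from each potential. This is done by an exact Gaussian computation along straight rays.

\subsection{Organization of the paper}
Section \ref{sec:pre} fixes notation. Section \ref{sec:slow} defines slow potentials and states two linear estimates for them. Section \ref{sec:LTSE} derives the long-time Strichartz estimate from these, and Section \ref{sec:lin} proves them. Section \ref{sec:global} completes the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:pre}
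\subsection{Notation}
From now on $d\ge5$ and $3<\gamma<4$. Constants depend only on $d$ and $\gamma$ unless we say otherwise. Set
\[
\beta=\gamma-3,\qquad\nu=4-\gamma=2-2s,\qquad\kappa=\tfrac1{10}\min\{\beta,\nu\},\qquad n_0=\lceil8/\beta\rceil,
\]
and fix a dyadic number $K_*\le(64dn_0)^{-1}$. The letters $K,N,\Lambda$ denote dyadic numbers, and $D=-i\nabla$.

Let $\chi$ be a smooth radial function with $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We write
\[
P_{\le N}=\chi(D/N),\qquad P_{>N}=1-P_{\le N},\qquad P_N=P_{\le N}-P_{\le N/2},\qquad P\coloneqq P_{>1}.
\]
Define exponents and spaces by
\[
\frac d{r_s}=\frac d2-s,\qquad\frac d{q_\pm}=\frac d2-1\mp\kappa,\qquad Y=L^{q_-}+L^{q_+},\qquad Y'=L^{q_-'}\cap L^{q_+'}.
\]
Then $\dot H^s\subset L^{r_s}$, $L^{2^*}\subset Y$ and $Y'\subset L^{2_*}$. Also,
\[
2<q_-<2^*<q_+\le\min\{d,\ 2(d-3),\ \tfrac{2d}{d-4}\}.
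\]
On a time interval $J$, we put $S(J)=C_tL_x^2\cap L_t^2L_x^{2^*}$ and $S'(J)=L_t^2L_x^{2_*}$.

\subsection{Basic Harmonic Analysis}
For $j=0,1$, let $k_j(x)=|x|^{-\gamma-j}\jp{x}^{j-d}$. Then $k_0\le k_1\in L^1$, and $|\nabla^jP_{>N}V|\lesssim k_j$ uniformly in $N\ge K_*$. By the Young and Hardy-Littlewood-Sobolev inequalities,
\begin{equation}\label{eq:HLS}
\|k_j*f\|_b\lesssim\|f\|_a\qquad\text{if }1<a\le b<\infty\text{ and }\tfrac da-\tfrac db\le d-\gamma-j.
\end{equation}
In particular,
\begin{equation}\label{eq:pot}
\|k_0*|f|^2\|_{d/2}\lesssim\|f\|_{L^d+L^{r_s}}^2,\qquad\|V*|f|^2\|_{d/2}\lesssim\|f\|_{r_s}^2.
\end{equation}
We set $V_1=P_{>K_*}V$ and $F_1(f)=(V_1*|f|^2)f$.

\begin{lemma}\label{lem:tri}
We have $\|(V_1*(f_1f_2))f_3\|_{Y'}\lesssim\|f_1\|_Y\|f_2\|_Y\|f_3\|_Y$.
\end{lemma}
\begin{proof}
Pair with a fourth function, and place each of the four in $L^{q_-}$ or $L^{q_+}$. Young's inequality then requires $V_1\in L^r$ for some $\frac dr\in[4-4\kappa,4+4\kappa]$. This holds because the interval lies in $(\gamma,d)$.
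\end{proof}

\subsection{Linear and Morawetz estimates}
Write $\cR F(t)=-i\int_{r<t}e^{i(t-r)\Delta}F(r)\,dr$. Functions on an interval $J=[0,T]$ are extended by zero.

\begin{prop}[Keel-Tao, {\cite[Theorem 1.2 and Lemma 4.1]{KT}}]\label{prop:KT}
In every dimension $d\ge3$,
\[
\|e^{it\Delta}f\|_S\lesssim\|f\|_2,\qquad\|\cR F\|_S\lesssim\|F\|_{S'+L_t^1L_x^2}.
\]
For $(\frac1a,\frac1b)$ in a neighborhood of $(\frac1{2^*},\frac1{2^*})$ and all $k\in\Z$,
\begin{equation}\label{eq:KT}
\Big\|\int_{2^k\le t-r<2^{k+1}}e^{i(t-r)\Delta}F(r)\,dr\Big\|_{L_t^2L_x^b}\lesssim2^{k(1-\frac d2(1-\frac1a-\frac1b))}\|F\|_{L_t^2L_x^{a'}}.
\end{equation}
\end{prop}

\begin{prop}[Interaction Morawetz estimate, \cite{GV10,MXZ09}]\label{prop:IM}
Smooth solutions of \eqref{eq:H} satisfy
\[
\int_J\iint\frac{|u(t,x)|^2|u(t,y)|^2}{|x-y|^3}\,dx\,dy\,dt\lesssim\|u_0\|_2^2\,\|u\|^2_{L_t^\infty(J;\dot H^{1/2})}.
\]
\end{prop}
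The Hartree term has a favorable sign in this estimate because $V$ is radially decreasing and $|\cdot|*|u|^2$ is convex.

\section{Slow potentials}\label{sec:slow}
Given $l\in\{1,\dots,d\}$, write $x=(x_l,x')$. For $K\le1$, let $I_j^K=[jK^{-2},(j+1)K^{-2})$ and define
\[
\|w\|_{K,p,l}\coloneqq K^{1+\frac{d-1}p}\sup_{j\in\Z}\Big\|\sup_{t\in I_j^K}|w(t,x)|\Big\|_{L^1_{x_l}L^p_{x'}}.
\]
These norms are invariant under spatial translations. By Young's inequality,
\begin{equation}\label{eq:bern}
\|P_{\le2K}w\|_{K,r,l}+K^{d/r}\|P_{\le2K}w\|_{L_t^\infty L_x^r}\lesssim\|w\|_{K,p,l},\qquad1\le p\le r\le\infty.
\end{equation}
We use two exponents, $p_*=\frac{d-1}{d-2}$ and $p_0=\frac{d-1}2$. Note that $p_*<p_0$.

\begin{mydef}[Slow potential]
A \emph{slow potential of size $\delta$} is a sum $W=\sum_{K\le K_*}W_K$, where $W_K(t)$ has Fourier support in $\{|\xi|\le2K\}$ and
\[
\max_l\|W_K\|_{K,p_*,l}\le\delta K^{\gamma-2}.
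\]
It may be complex valued.
\end{mydef}

By \eqref{eq:bern}, a slow potential satisfies
\begin{equation}\label{eq:WKr}
\|W_K\|_{L_t^\infty L_x^r}\lesssim\delta K^{\gamma-2-d/r},\qquad p_*\le r\le\infty.
\end{equation}
In particular, $W$ is bounded. So on $J=[0,T]$ the equation
\begin{equation}\label{eq:lin}
(i\p_t+\Delta)h=P(Wh+F),\qquad h(0)=h_0,
\end{equation}
has a unique solution in $S(J)$ for $h_0\in L^2$ and $F\in S'(J)$. The next two propositions are proved in Section \ref{sec:lin}. In both, $W$ is slow of sufficiently small size, and neither this size nor the implicit constant depends on $T$.

\begin{prop}[Strichartz estimate]\label{prop:L2}
If $\hat h_0$ is supported in $\{|\xi|\ge1\}$, then
\[
\|h\|_{S(J)}\lesssim\|h_0\|_2+\|F\|_{S'(J)}.
\]
This also holds for vector-valued $h$ and matrix-valued $W$.
\end{prop}

\begin{prop}[Uniform estimate]\label{prop:Linf}
If $h_0=0$, then $\|h\|_{L_t^\infty(J;Y)}\lesssim\|F\|_{L_t^\infty(J;Y')}$.
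\end{prop}

\section{Long-time Strichartz estimate}\label{sec:LTSE}
\subsection{Overview}
\begin{thm}[Long-time Strichartz estimate]\label{thm:LTSE}
There are constants $\epsilon,c,C>0$ with the following property. Let $u$ be a smooth solution which satisfies, on $J=[0,T]$,
\begin{equation}\label{eq:boot}
\|\nabla P_{\le1}u(t)\|_2+\|Pu(t)\|_{H^s}\le\epsilon.
\end{equation}
Put $\cM=\min\{T^{1/2},(1+\|u_0\|_2)^C\}$. Then, for all $N\ge2$,
\begin{equation}\label{eq:LTSE}
\|P_{>N}u\|_{S(J)}\lesssim\big\|\min\{|D|/N,1\}u_0\big\|_2+e^{-cN}\cM.
\end{equation}
\end{thm}

In this section we write
\[
v=P_{\le1}u,\qquad v'=P_{>1/4}v,\qquad W=(P_{\le K_*}V)*|u|^2,
\]
so that the nonlinearity is $Wu+F_1(u)$. By \eqref{eq:boot}, uniformly in time,
\begin{equation}\label{eq:sizes}
\|v\|_{L^{2^*}\cap L^\infty}+\|\nabla v\|_{L^2\cap L^\infty}+\|v'\|_2+\|Pu\|_{r_s}\lesssim\epsilon.
\end{equation}
Step 1 shows that $W$ is slow, and Step 2 gives crude bounds in terms of $\cM$. Steps 3 and 4 decompose $Pu=h+z$, where $h$ is analytic and $z$ is dispersive. The two pieces produce the two terms in \eqref{eq:LTSE}.

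\subsection{Step 1: The low-frequency potential}
\begin{lemma}\label{lem:slow}
The potential $W$ is slow of size $O(\epsilon^2)$.
\end{lemma}
\begin{proof}
Fix $l$, and let $X=L^1_{x_l}L^{p_*}_{x'}$. We first claim that
\begin{equation}\label{eq:current}
\|P_{\le1}(\bar u\nabla u)\|_X\lesssim\epsilon^2.
\end{equation}
For $f=P_{\le16}u$, H\"older's inequality and the Sobolev inequality in $x'$ give
\[
\|\bar f\nabla f\|_X\le\|f\|_{L^2_{x_l}L_{x'}^{2(d-1)/(d-3)}}\|\nabla f\|_2\lesssim\|\nabla f\|_2^2\lesssim\epsilon^2.
\]
In the remaining terms, the two factors have comparable frequencies, both at least $2$. Their sum is bounded in $L^1$ by $\|Pu\|_{H^{1/2}}^2\le\epsilon^2$. Bernstein's inequality now gives \eqref{eq:current}.

Put $W_K=(P_KV)*|u|^2$. We have
\[
\nabla|u|^2=2\operatorname{Re}(\bar u\nabla u),\qquad\p_t|u|^2=-2\nabla\cdot\im(\bar u\nabla u).
\]
The kernels $\nabla\Delta^{-1}P_KV$ and $\nabla P_KV$ have $L^1$ norms $O(K^{\gamma-d-1})$ and $O(K^{\gamma-d+1})$. Hence
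\[
\|W_K(t)\|_X+K^{-2}\|\p_tW_K(t)\|_X\lesssim\epsilon^2K^{\gamma-d-1}.
\]
By the fundamental theorem of calculus, the supremum of $|W_K|$ over $I_j^K\cap J$ obeys the same bound. Multiplying by $K^{1+(d-1)/p_*}=K^{d-1}$ proves the lemma.
\end{proof}

\subsection{Step 2: Crude bounds}
\begin{lemma}\label{lem:crude}
We have $\|u\|_{L_t^2L_x^{2^*}}\lesssim(1+\|u_0\|_2)^C$, and
\[
\|Wv'\|_{L_t^\infty Y'}\lesssim\epsilon^3,\qquad\|v\|_{L_t^2L_x^{2^*}}+\|Wv'\|_{S'}\lesssim\cM.
\]
\end{lemma}
\begin{proof}
Let $m=1+\|u_0\|_2$. Mass conservation and \eqref{eq:boot} give $\|u\|_{H^s}\lesssim m$. Since $|v|^2\lesssim\jp{x}^{-2d}*|u|^2$, Proposition \ref{prop:IM} gives $\|v\|_{L^4_{t,x}}^4\lesssim m^4$. For any $\lambda>0$,
\[
V*|u|^2\le2V*\big(|Pu|^2+|v|^21_{|v|\le\lambda}\big)+2\lambda^{-2}V*|v|^4.
\]
By \eqref{eq:pot}, the first term is $O(\epsilon^2+m^{4/r_s}\lambda^{2-4/r_s})$ in $L_t^\infty L_x^{d/2}$. Choose $\lambda$ to be a small multiple of a negative power of $m$, so that this quantity is small. Since $V\in L^1+L^\infty$ and $\|v\|_\infty\lesssim\|v\|_4$, the second term is $O(\lambda^{-2}m^4)$ in $L_t^1L_x^\infty$. Proposition \ref{prop:KT} now yields $\|u\|_{L_t^2L_x^{2^*}}\lesssim m+\lambda^{-2}m^5$.

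Next, \eqref{eq:WKr} gives $\|W\|_{d/(1\pm\kappa)}\lesssim\epsilon^2$, because $\kappa<\beta$. As $\|v'\|_2\lesssim\epsilon$, we get $\|Wv'\|_{Y'}\lesssim\epsilon^3$. This and \eqref{eq:sizes} prove the last assertion with $T^{1/2}$ in place of $\cM$. The bound by a power of $m$ follows from the first assertion and $\|W\|_{d/2}\lesssim\|u\|_{r_s}^2\lesssim m^2$.
\end{proof}

\subsection{Step 3: The analytic part}
Let $\Sigma=\{0,\pm e_1,\dots,\pm e_d\}$, and write $f^\sigma=e^{\sigma\cdot D}f$ for $\sigma\in\Sigma$. To say that $f^\sigma$ lies in a space means that the distribution $e^{\sigma\cdot\xi}\hat f$ is the Fourier transform of an element of that space. We use the identities
\[
(fg)^\sigma=f^\sigma g^\sigma,\qquad(\bar f)^\sigma=\overline{f^{-\sigma}}.
\]
They are clear when the Fourier supports are compact. They extend to the products below by applying $P_{\le N}$ to each factor and letting $N\to\infty$.

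\begin{lemma}\label{lem:h}
There is a solution $h\in S(J)$ of
\begin{equation}\label{eq:h}
(i\p_t+\Delta)h=P\big(W(v+h)+F_1(v+h)\big),\qquad h(0)=0,
\end{equation}
which satisfies, for $N\ge1$,
\begin{equation}\label{eq:hbounds}
\big\||h|+|\nabla h|\big\|_{L_t^\infty(L^{q_+}\cap L^\infty)}\lesssim\epsilon,\qquad\|P_{>N}h\|_{S(J)}\lesssim e^{-cN}\cM.
\end{equation}
\end{lemma}
\begin{proof}
Let $\cG_WF$ be the solution of \eqref{eq:lin} with $h_0=0$. By the Fourier supports, $P(Wv)=P(Wv')$. So \eqref{eq:h} can be written as
\[
h=\cG_W\big[Wv'+F_1(v+h)\big].
\]
The operator $e^{\sigma\cdot D}P_{\le4}$ has an integrable kernel. Hence $W^\sigma$ is slow of size $O(\epsilon^2)$. For the same reason, $v^\sigma$ and $(Wv')^\sigma$ obey the bounds on $v$ and $Wv'$ in \eqref{eq:sizes} and Lemma \ref{lem:crude}. Moreover,
\[
(\cG_WF)^\sigma=\cG_{W^\sigma}F^\sigma,\qquad F_1(f)^\sigma=\big(V_1*(f^\sigma\overline{f^{-\sigma}})\big)f^\sigma .
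\]
The first identity follows term by term from the Duhamel iteration.

Work in the Banach space with norm $\|h\|=\max_\sigma\|h^\sigma\|_{L_t^\infty Y}$. Consider the map $h\mapsto\cG_W[Wv'+F_1(v+h)]$ on the ball of radius $\epsilon$. By Proposition \ref{prop:Linf} and Lemma \ref{lem:tri}, its values are $O(\epsilon^3)$ and its Lipschitz constant is $O(\epsilon^2)$. It therefore has a fixed point $h$.

Since $J$ is bounded, the forcing terms lie in $S'(J)$, and so each $h^\sigma$ lies in $S(J)$. Apply Proposition \ref{prop:L2} and Lemma \ref{lem:tri}, with one factor in $L_t^2L_x^{2^*}$ and two in $L_t^\infty Y$. Together with Lemma \ref{lem:crude}, this gives
\[
\max_\sigma\|h^\sigma\|_S\lesssim\cM+\epsilon^2\max_\sigma\|h^\sigma\|_S.
\]
Thus $\max_\sigma\|h^\sigma\|_S\lesssim\cM$.

Finally, $h=\phi(D)\sum_\sigma h^\sigma$ with $\phi(\xi)=(\sum_\sigma e^{\sigma\cdot\xi})^{-1}$. This symbol and each of its derivatives are $O(e^{-|\xi|/\sqrt d})$. So $\phi(D)$ has a Schwartz kernel, and the kernel of $P_{>N}\phi(D)$ is $O(e^{-cN})$ in $L^1$. Both bounds in \eqref{eq:hbounds} follow.
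\end{proof}

\subsection{Step 4: The dispersive part}
Put $a=v+h$ and $z=u-a=Pu-h$. Then $z\in S(J)$, $z(0)=Pu_0$, and $z$ solves the real-linear equation
\begin{equation}\label{eq:z}
(i\p_t+\Delta)\zeta=P(W\zeta+\cL\zeta),\qquad\cL\zeta\coloneqq(V_1*|u|^2)\zeta+\big(V_1*(\zeta\bar u+a\bar\zeta)\big)a.
\end{equation}

\begin{lemma}\label{lem:L}
For $j=0,1$, we have $\|\cL\zeta\|_{W^{j,2_*}}\lesssim\epsilon^2\|\zeta\|_{W^{j,2^*}}$ at each time.
\end{lemma}
\begin{proof}
We use $|u|\le|v|+|Pu|$ and let derivatives of convolutions fall on $V_1$. By \eqref{eq:pot}, $V_1*|u|^2$ is $O(\epsilon^2)$ in $L^{d/2}$. By \eqref{eq:HLS},
\[
\|k_1*|v|^2\|_{d/2}+\|k_1*|Pu|^2\|_{d/3}\lesssim\epsilon^2 .
\]
Since $W^{1,2^*}\subset L^{2d/(d-4)}$, these bounds control the first term of $\cL\zeta$ and its gradient.

The second term and its gradient are bounded by a multiple of
\[
\big(k_1*(|\zeta|(|v|+|a|+|Pu|))\big)(|a|+|\nabla a|).
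\]
By \eqref{eq:sizes} and \eqref{eq:hbounds}, $|v|+|a|+|\nabla a|$ is $O(\epsilon)$ in $L^d\cap L^{2d/(d-4)}$. By \eqref{eq:HLS},
\[
\big\|k_1*(|\zeta|(|v|+|a|))\big\|_2+\big\|k_1*(|\zeta||Pu|)\big\|_{d/3}\lesssim\epsilon\|\zeta\|_{2^*}.
\]
For the last term we used $|\zeta||Pu|\in L^{d/(d-1-s)}$ and $0\le d-4-s\le d-\gamma-1$. H\"older's inequality completes the proof.
\end{proof}

Consider data $\zeta(0)$ with Fourier support in $\{|\xi|\ge1\}$. By Proposition \ref{prop:L2} and Lemma \ref{lem:L}, equation \eqref{eq:z} has a unique solution in $S(J)$, and $\|\zeta\|_S\lesssim\|\zeta(0)\|_2$. The vector $(\zeta,\nabla\zeta)$ solves a system whose potential has entries $W$ and $\nabla W$, and this potential is again slow of size $O(\epsilon^2)$. The same argument therefore gives $\|\nabla\zeta\|_S\lesssim\|\zeta(0)\|_{H^1}$.

Apply the $H^1$ bound to the data $PP_{\le N}u_0$ and the $L^2$ bound to $PP_{>N}u_0$. Adding the two solutions, we obtain
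\[
\|P_{>N}z\|_S\lesssim N^{-1}\|\nabla P_{\le N}u_0\|_2+\|P_{>N}u_0\|_2 .
\]
For $N\ge2$ we have $P_{>N}u=P_{>N}z+P_{>N}h$. Together with \eqref{eq:hbounds}, this proves Theorem \ref{thm:LTSE}. \qed

\section{Proofs of the linear estimates}\label{sec:lin}
\subsection{Overview}
We first prove a bilinear estimate by the double frequency decomposition, and deduce Proposition \ref{prop:L2}. We then interpolate its consequences with a pointwise kernel bound. This controls short terms of the Born series, and Proposition \ref{prop:Linf} follows by cutting long terms into short ones.

Let $\psi$ be an even smooth function on $\R$, equal to $1$ on $[-\frac1{2d},\frac1{2d}]$ and supported in $[-\frac1d,\frac1d]$. Put
\[
H_l=1-\psi(D_l),\qquad Q_l=H_l\prod_{m<l}\psi(D_m).
\]
These operators are convolutions with finite measures. Their symbols are supported in $\{|\xi_l|\ge\frac1{2d}\}$, and $\sum_lQ_l=1$ on $\{|\xi|\ge1\}$. We abbreviate $\ell_K=\log(1/K)$.

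\subsection{Bilinear estimate}
Fix a function $\Phi\sim\jp{x}^{-d-1}$ with compact Fourier support which dominates the absolute value of the kernel of $P_{\le2}$. A multiple of $\jp{x}^{-d-1}*|\varphi|^2$, with $0\neq\hat\varphi\in C_c^\infty$, will do. Put $\Phi_K=K^d\Phi(K\cdot)$.

For $K\le K_*$, we call $b\ge0$ a \emph{$(K,l)$-weight} if $b^2\le\Phi_K*|w|$ for some $w$ with $\|w\|_{K,p_0,l}\le K$. By Young's inequality, such a weight satisfies
\begin{equation}\label{eq:br}
\|b\|_{L_t^\infty L_x^r}\lesssim K^{\frac12-\frac dr},\qquad d-1\le r\le\infty.
\end{equation}

\begin{lemma}[Bilinear estimate]\label{lem:bil}
If $b$ is a $(K,l)$-weight and $\hat f$ is supported in $\{|\xi_l|\ge\frac1{4d}\}$, then
\[
\|b\,e^{it\Delta}f\|_{L^2_{t,x}(\R\times\R^d)}\lesssim\|f\|_2.
\]
\end{lemma}
\begin{proof}
Let $\mu_j=\Phi_K*\sup_{I_j^K}|w|$. Then $b^2\le\mu_j$ on $I_j^K$, and $\|\mu_j\|_{L^1_{x_l}L^{p_0}_{x'}}\lesssim K^{-2}$. Split $f=\sum f_Q$ into frequency cubes of side $K$. Since $\mu_j$ has frequency $O(K)$, only cubes at distance $O(K)$ interact. As $\mu_j\ge0$, we get
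\[
\int\mu_j|e^{it\Delta}f|^2dx\lesssim\sum_Q\int\mu_j|e^{it\Delta}f_Q|^2dx.
\]
By orthogonality, it suffices to treat one cube.

Choose $\xi\in Q$ with $|\xi_l|\ge\frac1{4d}$. By Galilean invariance, $|e^{it\Delta}f_Q|(x)=|g(t,x-2t\xi)|$, where $g$ is a free wave of frequency $O(K)$ and $\|g(0)\|_2=\|f_Q\|_2$. Put
\[
g_j=\sup_{t\in I_j^K}|g|,\qquad\tilde\mu_j(x)=\int_\R\mu_j(x+2t\xi)\,dt.
\]
Use orthogonal coordinates $(x_\parallel,x_\perp)$ with $x_\parallel$ along $\xi$. Then $\tilde\mu_j$ depends only on $x_\perp$, and so
\[
\int_{I_j^K}\int\mu_j|e^{it\Delta}f_Q|^2dx\,dt\le\int\tilde\mu_jg_j^2\,dx\le\|\tilde\mu_j\|_{L^{p_0}_{x_\perp}}\|g_j\|_{X}^2,\qquad X\coloneqq L_{x_\perp}^{\frac{2(d-1)}{d-3}}L^2_{x_\parallel}.
\]
The orthogonal projection of $\{x_l=0\}$ onto $\xi^\perp$ is a bijection with Jacobian at most $1$. By Minkowski's inequality,
\[
\|\tilde\mu_j\|_{L^{p_0}_{x_\perp}}\le\|\tilde\mu_j\|_{L^{p_0}(\{x_l=0\})}\le\frac1{2|\xi_l|}\|\mu_j\|_{L^1_{x_l}L^{p_0}_{x'}}\lesssim K^{-2}.
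\]
On the other hand, $g_j\le\int_{I_j^K}(K^2|g|+|\Delta g|)\,dt$. Therefore
\[
\sum_j\|g_j\|_X^2\lesssim K^2\|g\|_{L_t^2X}^2+K^{-2}\|\Delta g\|_{L_t^2X}^2\lesssim K^2\|f_Q\|_2^2.
\]
The last step uses Plancherel's theorem in $x_\parallel$, Minkowski's inequality, and the endpoint Strichartz estimate in $\R^{d-1}$. Summing over $j$ proves the lemma.
\end{proof}

\begin{lemma}[Retarded estimates]\label{lem:ret}
Let $b$ be a $(K,l)$-weight and $b'$ a $(K',l)$-weight. Let $Q$ be convolution with a measure of bounded total variation whose Fourier transform is supported in $\{|\xi_l|\ge\frac1{4d}\}$. Then
\[
\|b\,\cR Q(b'g)\|_{L^2_{t,x}}\lesssim\ell_K\ell_{K'}\|g\|_{L^2_{t,x}},\quad
\|b\,\cR QF\|_{L^2_{t,x}}\lesssim\ell_K\|F\|_{S'},\quad
\|\cR Q(b'g)\|_{S}\lesssim\ell_{K'}\|g\|_{L^2_{t,x}}.
\]
\end{lemma}
\begin{proof}
The $L_t^\infty L_x^2$ part of the third estimate is dual to Lemma \ref{lem:bil}. For the rest, write $\cR=\sum_{k\in\Z}\cR_k$ by inserting a dyadic partition of unity $\vartheta(2^{-k}(t-r))$, with $\vartheta\in C_c^\infty((\frac12,2))$. By Fourier inversion, this cutoff is an average of products $e^{i\tau t}e^{-i\tau r}$, with weights of bounded total mass.

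It follows from Lemma \ref{lem:bil}, the homogeneous Strichartz estimate, and their duals that each of the three estimates holds for $\cR_k$ with constant $O(1)$.

It also follows that \eqref{eq:KT} holds for $\cR_k$. Combine it with H\"older's inequality and \eqref{eq:br}, taking $r$ slightly below $d$ when $k\ge0$ and slightly above $d$ when $k<0$. This bounds the three operators by $2^{-c|k|}$ times $(KK')^{-2}$, $K^{-2}$ and $(K')^{-2}$, respectively. Summing the smaller of the two bounds over $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
Put $b_K=(|W_K|/\delta K^\beta)^{1/2}$. By \eqref{eq:bern}, a fixed multiple of $b_K$ is a $(K,l)$-weight for every $l$. The quantity
\[
A=\sup_K\ell_K^{-1}\|b_Kh\|_{L^2_{t,x}(J\times\R^d)}
\]
is finite, by \eqref{eq:br} with $r=\infty$. We can write $W_Kh=\delta K^\beta b_Kg_K$ with $|g_K|\le b_K|h|$. Insert $\sum_lQ_l$ in Duhamel's formula and apply Proposition \ref{prop:KT} and Lemmas \ref{lem:bil} and \ref{lem:ret}. This gives
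\[
A+\|h\|_S\lesssim\|h_0\|_2+\|F\|_{S'}+\delta A\sum_{K\le K_*}K^\beta\ell_K^2.
\]
The sum converges because $\beta>0$, so the last term is absorbed when $\delta$ is small.
\end{proof}

\subsection{Decay of short Born terms}
Fix $\eta=\beta/(16n_0)$. In this subsection $1\le n\le2n_0$, and the frequencies $K_1,\dots,K_n\le K_*$ satisfy
\begin{equation}\label{eq:comp}
K_{\max}\le K_{\min}^\eta.
\end{equation}
Let $U_j=P_{\le2K_j}w_j$. For $t_0<t_1$, put $T=t_1-t_0$ and
\[
B=\int_{t_0<r_1<\dots<r_n<t_1}e^{i(t_1-r_n)\Delta}U_n(r_n)e^{i(r_n-r_{n-1})\Delta}\cdots U_1(r_1)e^{i(r_1-t_0)\Delta}\,dr.
\]
By the choice of $K_*$, the total frequency shift caused by the $U_j$ is at most $4\sum K_j\le\frac1{8d}$. Let $Q$ be a smooth multiplier in $\xi_l$ which equals $1$ for $|\xi_l|\ge\frac3{8d}$ and vanishes for $|\xi_l|\le\frac1{4d}$.

\begin{lemma}[$L^2$ bound]\label{lem:B2}
If $\|w_j\|_{K_j,p_0,l}\le K_j$ for all $j$, then $\|BH_l\|_{L^2\to L^2}\lesssim\prod\ell_{K_j}^2$.
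\end{lemma}
\begin{proof}
All intermediate waves have $|\xi_l|\ge\frac3{8d}$, so we may insert $Q$ after each $U_j$. Factor $U_j$ as $b_j\theta_jb_j$, where $b_j=|U_j|^{1/2}1_{[t_0,t_1]}$ is a $(K_j,l)$-weight and $|\theta_j|\le1$. Apply Lemma \ref{lem:bil} at the right end, its dual at the left end, and Lemma \ref{lem:ret} in between.
\end{proof}

\begin{lemma}[Kernel bound]\label{lem:Binf}
If $\|w_j\|_{K_j,1,l}\le K_j$ for all $j$, then $\|BH_l\|_{L^1\to L^\infty}\lesssim T^{-d/2}$.
\end{lemma}
\begin{proof}
We translate time so that $t_0=0$. The position of the grids $\{I_m^K\}$ plays no role. Let $G_T$ be the kernel of $e^{iT\Delta}$, and write the kernel of $B$ as $G_T(x-y)\Theta(x,y)$.

\smallskip
\emph{(a) An exact formula.} Set
\[
X_j=y+\frac{r_j}T(x-y),\qquad\theta(r,r')=\frac{\min(r,r')\,(T-\max(r,r'))}T.
\]
Replace each $U_j$ by a plane wave $e^{ik_j\cdot x}$. By repeated use of Galilean invariance, the integrand of $\Theta$ becomes
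\begin{equation}\label{eq:bridge}
\exp\Big(i\sum_jk_j\cdot X_j-i\sum_{j,m}\theta(r_j,r_m)\,k_j\cdot k_m\Big).
\end{equation}
This is the Schr\"odinger analogue of the characteristic function of the Brownian bridge. It shows that $\Theta(x,\cdot)$ has frequency at most $\frac1{8d}$. Since $\|\widehat{U_j}(r)\|_1\lesssim K_j$, it also gives $|\Theta|\lesssim T^n\prod K_j$. This proves the lemma when $T\le K_{\max}^{-1}$.

\smallskip
\emph{(b) Reduction to Gaussians.} Because $U_j$ has frequency $O(K_j)$, we can write
\[
U_j(r,x)=\int e^{-K_j^2|x-y_j|^2/2}\,\tilde w_j(r,y_j)\,dy_j,\qquad\sup_m\Big\|\sup_{r\in I_m^{K_j}}|\tilde w_j|\Big\|_{L^1}\lesssim K_j.
\]
Let $A$ be the nonnegative $n\times n$ matrix with entries $2K_jK_m\theta(r_j,r_m)$. For each coordinate $\alpha\in\{1,\dots,d\}$, let $Z^\alpha\in\R^n$ have entries $K_j(X_j-y_j)_\alpha$. Integrating \eqref{eq:bridge} against the Fourier transforms of the $n$ Gaussians gives
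\[
\prod_{\alpha=1}^d\det(1+iA)^{-1/2}\exp\big(-\tfrac12\jp{(1+iA)^{-1}Z^\alpha,Z^\alpha}\big).
\]
The real part of $(1+iA)^{-1}$ is $(1+A^2)^{-1}$. If $\zeta$ is a standard Gaussian vector in $\R^n$, then
\[
\mathbb E\,e^{-|Z-A\zeta|^2/2}=\det(1+A^2)^{-1/2}\exp\big(-\tfrac12\jp{(1+A^2)^{-1}Z,Z}\big).
\]
Discard the exponentials with $\alpha\ne l$, and use $\det(1+A^2)\gtrsim\det(1+A)^2$. The modulus of the product is then at most a multiple of
\begin{equation}\label{eq:gauss}
\det(1+A)^{-\frac{d-2}2}\;\mathbb E\,e^{-|Z^l-A\zeta|^2/2}.
\end{equation}

\smallskip
\emph{(c) The determinant.} Call $\prod_jI_{m_j}^{K_j}$ a \emph{box}; all integrals and suprema over a box are restricted to the time simplex. We claim that
\begin{equation}\label{eq:det}
\sum_{\text{boxes}}\ \sup_{\text{box}}\ \det(1+A)^{-\frac{d-2}2}\lesssim1.
\end{equation}
For this claim only, relabel the variables so that $K_1\ge\dots\ge K_n$. The matrix $1+A$ is the covariance of the variables $\mathsf n_j+\sqrt2K_j\mathsf b(r_j)$, where $\mathsf b$ is a Brownian bridge on $[0,T]$ and the $\mathsf n_j$ are independent standard Gaussians. Its determinant is the product of the successive conditional variances.

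Conditioning on all $\mathsf n_m$ and $\mathsf b(r_m)$ with $m<j$ can only decrease the $j$th variance. The conditional variance of $\mathsf b(r_j)$ is then at least half the distance from $r_j$ to the nearest known time. Hence
\[
\det(1+A)\ge\prod_j\big(1+K_j^2\dist(r_j,\{0,T,r_1,\dots,r_{j-1}\})\big).
\]
Because of the ordering of the $K_j$, the right side varies by a bounded factor on each box. Sum over $m_n$ first, then over $m_{n-1}$, and so on. Each sum is $O(1)$ because $\frac{d-2}2>1$. This proves \eqref{eq:det}.

A box has volume $\prod K_j^{-2}$. So (b) and \eqref{eq:det} already give
\begin{equation}\label{eq:crudeTheta}
|\Theta(x,y)|\lesssim\prod K_j^{-1}\qquad\text{for all }x,y.
\end{equation}

\smallskip
\emph{(d) Fast rays.} Suppose that $\upsilon=(x_l-y_l)/T$ satisfies $|\upsilon|\ge\frac1{8d}$. Fix the centers $y_j$. The $j$th entry of $Z^l-A\zeta$ is $K_j\Psi_j(r)$, where
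\[
\Psi_j(r)=\upsilon r_j-2\sum_m\theta(r_j,r_m)K_m\zeta_m+\text{const}.
\]
The function $\theta$ is $1$-Lipschitz in each variable. On the event $\sum K_m|\zeta_m|\le\frac1{64d}$, we therefore have
\[
|\Psi(r)-\Psi(r')|_\infty\ge\tfrac1{16d}|r-r'|_\infty.
\]
On this event, a change of variables gives $\int e^{-|Z^l-A\zeta|^2/2}dr\lesssim\prod K_j^{-1}$. The complementary event has probability $O(e^{-c/K_{\max}^2})$, which is $O(K_{\min}^n)$ by \eqref{eq:comp}. Hence
\[
\int_{\text{box}}\mathbb E\,e^{-|Z^l-A\zeta|^2/2}\,dr\lesssim\prod K_j^{-1},
\]
uniformly in the box and the centers. Combining this with (b) and \eqref{eq:det}, we find that $|\Theta(x,y)|\lesssim1$ on fast rays.

\smallskip
\emph{(e) Slow rays.} Let $T\ge K_{\max}^{-1}$. The kernel of $BH_l$ is obtained by applying $H_l$ to $G_T(x-y)\Theta(x,y)$ in the variable $y$. Split this function with the cutoff $\psi(4(x_l-y_l)/T)$.

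The part carrying $1-\psi$ is $O(T^{-d/2})$ by (d), since $H_l$ is bounded on $L^\infty$. Up to a factor of size $T^{-d/2}$ which is independent of $y_l$, the other part is
\[
H_l(g\Theta)=H_l\big((Qg)\Theta\big),\qquad g(y_l)=\psi\Big(\frac{4(x_l-y_l)}T\Big)e^{i(x_l-y_l)^2/4T}.
\]
Here we used the frequency support of $\Theta$ from (a). The phase of $g$ has derivative at most $\frac1{8d}$ on the support of $g$, whereas $Q$ is supported in $\{|\xi_l|\ge\frac1{4d}\}$. Non-stationary phase gives $\|Qg\|_\infty\lesssim_MT^{-M}$ for every $M$. By \eqref{eq:comp} and \eqref{eq:crudeTheta},
\[
\|(Qg)\Theta\|_\infty\lesssim_MK_{\min}^{\eta M-n}.
\]
Taking $M\ge n/\eta$ completes the proof.
\end{proof}

\begin{lemma}[Interpolated bound]\label{lem:Bq}
If $\|w_j\|_{K_j,p_*,l}\le K_j$ for all $j$, then
\[
\|BH_l\|_{L^{q'}\to L^q}\lesssim T^{-d(\frac12-\frac1q)}\prod\ell_{K_j}^2,\qquad2\le q\le2(d-3).
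\]
\end{lemma}
\begin{proof}
Since $p_*<p_0$, the proof of Lemma \ref{lem:B2} and \eqref{eq:bern} give the case $q=2$. It remains to treat $q=2(d-3)$.

Let $\frac1{p(z)}=\frac{1-z}{p_0}+z$. Then $p(z_*)=p_*$ for $z_*=\frac{d-4}{d-3}$. On each time interval $I_m^{K_j}$, put
\[
\mu=\sup_{I_m^{K_j}}|w_j|,\qquad\bar\mu(x_l)=\|\mu(x_l,\cdot)\|_{p_*},\qquad
w_j^z=K_j^{(d-1)(\frac1{p_*}-\frac1{p(z)})}\Big(\frac\mu{\bar\mu}\Big)^{\frac{p_*}{p(z)}-1}w_j,
\]
with $w_j^z=0$ where $\mu=0$. Then $w_j^{z_*}=w_j$, and
\[
\|w_j^z\|_{K_j,p(\operatorname{Re}z),l}\le K_j\qquad\text{for }0\le\operatorname{Re}z\le1.
\]
The potentials $P_{\le2K_j}w_j^z$ are bounded and analytic in $z$. So the corresponding operators $B^zH_l$ form a bounded analytic family on $L^2$. Apply Stein's interpolation theorem, using Lemma \ref{lem:B2} on $\operatorname{Re}z=0$ and Lemma \ref{lem:Binf} on $\operatorname{Re}z=1$. This gives the claim for $q=\frac2{1-z_*}=2(d-3)$.
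\end{proof}

\subsection{Summation of the Born series}
\begin{proof}[Proof of Proposition \ref{prop:Linf}]
Define the \emph{chains}
\[
\cB[K_1,\dots,K_n]=\cR PW_{K_n}\,\cR P\cdots W_{K_1}\,\cR P,\qquad\cB[\,]=\cR P.
\]
Then $h=\sum_{n\ge0}\sum_{K_1,\dots,K_n}\cB[K_1,\dots,K_n]F$. The series converges in $C(J;L^2)$, because $\sum\|W_K\|_\infty<\infty$ and $J$ is bounded. Below, $\|\cB\|$ is the operator norm from $L_t^\infty Y'$ to $L_t^\infty Y$.

Suppose that the time kernel of a chain maps $L^{q_\pm'}$ to $L^{q_\pm}$ with norm at most $A|t-r|^{-1\mp\kappa}$. Using $q_-$ for $t-r\le1$ and $q_+$ for $t-r\ge1$, we get $\|\cB\|\lesssim A$. In particular, the free dispersive estimate gives $\|\cB[\,]\|\lesssim1$.

\smallskip
\emph{Short chains with comparable frequencies.} Let $1\le n\le2n_0$, and assume \eqref{eq:comp}. Insert $\sum_lQ_l$ at the right end of the chain. Write each $P$, and each factor $\psi(D_m)$ of $Q_l$, as an average of translations. Moving these translations to the right only translates the potentials. Thus the time kernel is an average of operators $BH_l$ composed with translations. Since $W_K=P_{\le2K}W_K$, Lemma \ref{lem:Bq} applies, and
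\begin{equation}\label{eq:level1}
\|\cB[K_1,\dots,K_n]\|\lesssim\prod\delta K_j^\beta\ell_{K_j}^2\lesssim\prod\delta K_j^{3\beta/4}.
\end{equation}

\smallskip
\emph{Short chains.} A chain can be \emph{cut} at any index:
\[
\cB[K_1,\dots,K_n]=\cB[K_{j+1},\dots,K_n]\,W_{K_j}\,\cB[K_1,\dots,K_{j-1}].
\]
By H\"older's inequality and \eqref{eq:WKr} with $\frac dr\in\{2,2\pm2\kappa\}$, the cost of the cut factor is
\begin{equation}\label{eq:cut}
\|W_K\|_{Y\to Y'}\lesssim\delta K^{\gamma-4-2\kappa}\le\delta K^{\beta/2}K^{-2}.
\end{equation}
Let $n\le2n_0$, and cut at every index with $K_j>K_{\min}^\eta$. The remaining subchains satisfy \eqref{eq:comp}, and one of them contains $K_{\min}$. By \eqref{eq:level1} and \eqref{eq:cut},
\begin{equation}\label{eq:level2}
\|\cB[K_1,\dots,K_n]\|\lesssim K_{\min}^{\beta/4-2n\eta}\prod\delta K_j^{\beta/2}\le\prod\delta K_j^{\beta/2}.
\end{equation}

\smallskip
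\emph{Long chains.} For general $n$, divide the indices into consecutive groups of $n_0$, leaving fewer than $n_0$ at the end. In each full group, cut at an index where $K_j$ is largest. The subchains have length at most $2n_0$, so \eqref{eq:level2} applies to them. The loss $K^{-2}$ in \eqref{eq:cut} is at most the product of $K_j^{-2/n_0}\le K_j^{-\beta/4}$ over the group. Hence
\[
\|\cB[K_1,\dots,K_n]\|\le C^{n+1}\delta^n\prod K_j^{\beta/4}.
\]
For small $\delta$, this is summable over $n$ and the $K_j$.
\end{proof}

\section{Global existence and scattering}\label{sec:global}
\subsection{Almost conservation}
For $\Lambda\ge16$, define the modified energy
\[
\cE_\Lambda(u)=\frac12\|\nabla P_{\le16\Lambda}u\|_2^2+\frac14\int\big((P_{\le\Lambda}V)*|u|^2\big)|u|^2dx.
\]
Both terms are nonnegative, since $\hat V$ is a positive multiple of $|\xi|^{\gamma-d}$. We truncate the kernel and leave the density unchanged, so that no sextic terms appear in the derivative.

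\begin{lemma}\label{lem:energy}
If $u$ is a smooth solution satisfying \eqref{eq:boot}, then
\[
\Big|\frac d{dt}\cE_\Lambda(u)\Big|\lesssim\epsilon^2\sum_{N\ge\Lambda/8}\Lambda N\|P_{>N}u\|_{2^*}^2.
\]
\end{lemma}
\begin{proof}
Put
\[
M=-\Delta P_{\le16\Lambda}^2,\qquad A=-\Delta-M,\qquad U^\flat=(P_{\le\Lambda}V)*|u|^2,\qquad U^\sharp=(P_{>\Lambda}V)*|u|^2.
\]
The equation and the identity $\p_t|u|^2=-2\im(\bar u\Delta u)$ give
\[
\frac d{dt}\cE_\Lambda(u)=\int U^\flat\im(\bar uAu)\,dx-\int U^\sharp\im(\bar uMu)\,dx.
\]

For the first integral, write $A=\sum_{N\ge16\Lambda}A_N$ with $A_N=AP_N$. The $N$th term equals $\frac1{2i}\int\bar u\,[U^\flat,A_N]u\,dx$. By the Fourier supports, we may replace both copies of $u$ by $P_{>N/8}u$. The kernel of $A_N$ has first absolute moment $O(N)$. The term is therefore
\[
O\big(N\|\nabla U^\flat\|_{d/2}\|P_{>N/8}u\|_{2^*}^2\big).
\]
By Lemma \ref{lem:slow}, \eqref{eq:WKr} and \eqref{eq:pot},
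\[
\|\nabla U^\flat\|_{d/2}\lesssim\sum_{K\le K_*}\epsilon^2K^{\beta}+\Lambda\|V_1*|u|^2\|_{d/2}\lesssim\epsilon^2\Lambda.
\]
This gives the required bound for the first integral.

For the second, write $u=u'+u''$ with $u''=P_{>\Lambda/8}u$. Convolution with $P_{>\Lambda}V$ annihilates $|u'|^2$ and $\bar u'Mu'$. So the integral is bounded by a few terms of the form
\[
\Lambda^2\iint k_0(x-y)\,|u''f|(y)\,|g''g|(x)\,dx\,dy,\qquad g''\in\{u'',\Lambda^{-2}Mu''\}.
\]
Here $f$ and $g$ are convolutions of $u$ with measures of bounded total variation, so they are $O(\epsilon)$ in $L^d+L^{r_s}$. By Cauchy-Schwarz and \eqref{eq:pot}, each term is at most
\[
\Lambda^2\Big(\int(k_0*|g|^2)|u''|^2\Big)^{1/2}\Big(\int(k_0*|f|^2)|g''|^2\Big)^{1/2}\lesssim\epsilon^2\Lambda^2\|u''\|_{2^*}^2.\qedhere
\]
\end{proof}

\subsection{A priori bound}
We measure the data by
\[
\cD_\Lambda(f)=\int\min\{|\xi|^2,\Lambda|\xi|\}|\hat f|^2d\xi+\int\big((P_{\le\Lambda}V)*|f|^2\big)|f|^2dx.
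\]

\begin{prop}\label{prop:apriori}
There are constants $\epsilon_0,C_0>0$ with the following property. Let $u$ be a smooth solution, let $0<T<\infty$, and put $R=2+\min\{T,\|u_0\|_2\}$. Suppose that
\begin{equation}\label{eq:data}
\Lambda\ge C_0\log R,\qquad\cD_\Lambda(u_0)+\int_{|\xi|\ge\Lambda}|\xi|^{2s}|\hat u_0|^2d\xi\le\epsilon_0^2.
\end{equation}
Then $\|u\|_{Z([0,T])}\lesssim R^C$.
\end{prop}
\begin{proof}
Let $\epsilon$ be as in Theorem \ref{thm:LTSE}. At time $0$, the left side of \eqref{eq:boot} is $O(\epsilon_0)$. Suppose that \eqref{eq:boot} holds on $J=[0,T']\subset[0,T]$. Then $\cM\le R^C\le e^{C\Lambda/C_0}$. If $C_0$ is large in terms of $\epsilon_0$, it follows that $e^{-cN}\cM\le\epsilon_0N^{-2}$ for all $N\ge\Lambda/8$. Also,
\[
\sum_{N\ge\Lambda/8}(\Lambda N+N^{2s})\min\{|\xi|/N,1\}^2\lesssim\min\{|\xi|^2,\Lambda|\xi|\}+|\xi|^{2s}1_{|\xi|\ge\Lambda}.
\]
Theorem \ref{thm:LTSE} and \eqref{eq:data} now give
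\begin{equation}\label{eq:high}
\sum_{N\ge\Lambda/8}(\Lambda N+N^{2s})\|P_{>N}u\|_{S(J)}^2\lesssim\epsilon_0^2.
\end{equation}
Since $\cE_\Lambda(u_0)\lesssim\cD_\Lambda(u_0)$, Lemma \ref{lem:energy} yields $\cE_\Lambda(u(t))\lesssim\epsilon_0^2$ on $J$. Consequently,
\[
\|\nabla P_{\le1}u\|_2+\|Pu\|_{H^s}\lesssim\|\nabla P_{\le16\Lambda}u\|_2+\|P_{>\Lambda}u\|_{H^s}\lesssim\epsilon_0
\]
on $J$. For small $\epsilon_0$, this improves \eqref{eq:boot}. By continuity, \eqref{eq:boot} and \eqref{eq:high} hold on all of $[0,T]$.

By \eqref{eq:high}, Bernstein's inequality, and Littlewood-Paley theory, $\|P_{>\Lambda}u\|_Z\lesssim\epsilon_0$. The function $P_{\le\Lambda}u$ is $O(\epsilon_0)$ in $L_t^\infty L_x^{2^*}$. By this bound and Lemma \ref{lem:crude}, it is also $O(\cM)$ in $L_t^2L_x^{2^*}$. Interpolating in time completes the proof.
\end{proof}

\subsection{Choice of scale}
\begin{lemma}\label{lem:sum}
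For $f\in\dot H^s$, we have
\[
\sum_NN^{-\nu}\cD_N(f)\lesssim\|f\|_{\dot H^s}^2+\|f\|_{\dot H^s}^4.
\]
Each $\cD_N$ is continuous on $\dot H^s$.
\end{lemma}
\begin{proof}
Since $0<\nu<1$,
\[
\sum_NN^{-\nu}\min\{|\xi|^2,N|\xi|\}\lesssim|\xi|^{2s},\qquad\sum_NN^{-\nu}\chi(\xi/N)|\xi|^{\gamma-d}\lesssim|\xi|^{4s-d}.
\]
For $\rho=|f|^2$, the Hardy-Littlewood-Sobolev and Sobolev inequalities give
\[
\int|\xi|^{4s-d}|\hat\rho|^2d\xi\lesssim\|\rho\|_{r_s/2}^2\lesssim\|f\|_{\dot H^s}^4.
\]
The same bounds show that $\cD_N$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u_0\in\dot H^s$, and let $u$ be the solution with maximal lifespan $I$. By time reversal, it is enough to consider positive times. In part (1), fix $T<\infty$ and put $R_0=T$. In part (2), put $R_0=\|u_0\|_2$ and let $T<\infty$ be arbitrary.

By Lemma \ref{lem:sum}, the numbers $\omega_k=2^{-k\nu}\cD_{2^k}(u_0)$ are summable. Hence $\omega_k\le1/k$ for infinitely many $k$. For such a $k$, choose a dyadic $\Lambda\in[2C_0k,4C_0k)$, and rescale by \eqref{eq:scaling} with $\lambda=\Lambda2^{-k}$. Then
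\[
\cD_\Lambda(u_\lambda(0))=\Lambda^\nu\omega_k\lesssim k^{\nu-1},\qquad
\int_{|\xi|\ge\Lambda}|\xi|^{2s}|\widehat{u_\lambda}(0)|^2d\xi=\int_{|\xi|\ge2^k}|\xi|^{2s}|\hat u_0|^2d\xi.
\]
Both quantities tend to $0$ as $k\to\infty$ along this subsequence. The rescaled time is $\lambda^{-2}T\le4^kT$, and the rescaled $L^2$ norm is $\lambda^{-s}\|u_0\|_2\le4^k\|u_0\|_2$. So the rescaled value of $R$ is at most $2+4^kR_0$, and for large $k$,
\[
C_0\log(2+4^kR_0)<2C_0k\le\Lambda.
\]
Fix a $k$ for which both inequalities in \eqref{eq:data} hold strictly. It depends only on $u_0$ and $R_0$.

Choose smooth data $u_0^n\to u_0$ in $\dot H^s$. In part (2), choose them also with $\|u_0^n\|_2\le\|u_0\|_2$. For large $n$, the rescaled data satisfy \eqref{eq:data}. By Proposition \ref{prop:apriori} and the scale invariance of $Z$, the corresponding solutions obey
\[
\|u^n\|_{Z([0,T])}\lesssim(2+4^kR_0)^C.
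\]
By Theorem \ref{thm:LWP}(1), the same bound holds for $u$ on $I\cap[0,T]$. By Theorem \ref{thm:LWP}(2), $T\in I$. This proves part (1).

In part (2), the bound does not depend on $T$. Hence $\|u\|_{Z(\R)}<\infty$, and $u$ scatters in $H^s$ by Theorem \ref{thm:LWP}(3).
\end{proof}

\end{document}
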